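\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\supp}{supp}
\newcommand{\X}{\tilde X}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\title[Homological rigidity in negative curvature]{Homological rigidity and amalgamated products in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a discrete torsion free group of isometries of a Cartan--Hadamard manifold of curvature $-b^2\le K\le -1$. Suppose that the homology of $C$ relative to its parabolic subgroups is nonzero in some degree $k\ge2$, for some coefficients. We prove that the critical exponent $\delta(C)$ takes its least possible value $k-1$ only if $C$ is a lattice in a totally geodesic real hyperbolic $k$-space. No finiteness is assumed. We also prove that the relative cohomological dimension of $C$ is at most $\delta(C)+1$, with the same rigidity, which settles a conjecture of M.~Kapovich. The only exceptions to this second rigidity are infinitely generated groups of dimension two, and we construct one. As a consequence, the rigidity theorem of Besson, Courtois and Gallot for amalgamated products extends to manifolds of finite volume.
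\end{abstract}

\maketitle

\section{Introduction}

The critical exponent of a discrete group $C$ of isometries of a Cartan--Hadamard manifold is
$$
\delta(C)=\inf\Big\{s>0 \ \Big|\ \sum_{\gamma\in C}e^{-s\,d(x,\gamma x)}<\infty\Big\}.
$$
Y.~Shalom \cite{sh} showed that a lattice of $PO(n,1)$ splits only over subgroups of critical exponent at least $n-2$. He suggested that the extremal splittings are those given by totally geodesic hypersurfaces. G.~Besson, G.~Courtois and S.~Gallot confirmed this for compact manifolds, and allowed the curvature to vary.

\begin{theorem}[\cite{bcg1,bcg}]\label{bcg}
Let $\Gamma$ be the fundamental group of a compact manifold of dimension $n\ge3$ and curvature at most $-1$. If $\Gamma=A\ast_CB$ with $A\ne\Gamma\ne B$, then $\delta(C)\ge n-2$. Equality holds exactly when $C$ acts cocompactly on a totally geodesic copy of $\HH^{n-1}$.
\end{theorem}

The splitting provides a nonzero class in $H_{n-1}(C)$, and this class is responsible for the inequality. The proof of the equality case in \cite{bcg} uses more: the class has codimension one, and $C$ lies in a cocompact group. Our first purpose is to show that a homology class suffices, whatever its degree and its coefficients.

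From now on, $(\X,\tilde g)$ is a Cartan--Hadamard manifold of dimension $n$ with $-b^2\le K_{\tilde g}\le-1$ for some $b$. For a discrete torsion free group $C$ of isometries of $\X$, let $\Pi$ be a set of representatives of the conjugacy classes of maximal parabolic subgroups. It may be empty or infinite. We write $H_*(C,\Pi;V)$ for the relative homology with coefficients in a $\ZZ C$-module $V$, cf.\ \cite{be2}. We write $\cd(C,\Pi)$ for the largest $k$ such that $H^k(C,\Pi;V)\neq0$ for some $V$.

We call a discrete group a \emph{$k$-lattice} if it preserves a totally geodesic submanifold of $\X$ isometric to the real hyperbolic space $\HH^k$ of curvature $-1$, with a quotient of finite volume. A $k$-lattice has critical exponent $k-1$.

\begin{theorem}\label{hom}
Let $C$ be a discrete torsion free group of isometries of $\X$. Assume that $H_k(C,\Pi;V)\ne0$ for some $k\ge2$ and some $\ZZ C$-module $V$. Then $\delta(C)\ge k-1$, and equality holds if and only if $C$ is a $k$-lattice.
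\end{theorem}

\begin{rem}
(i) The new part of Theorem \ref{hom} is the equality case. The inequality is due to M.~Kapovich \cite{ka} in $\HH^n$, and C.~Connell, D.~B.~McReynolds and S.~Wang \cite{cmw} extended his vanishing theorem to variable curvature.

(ii) Rigidity was known for convex cocompact groups, even in $CAT(-1)$ spaces (M.~Bonk and B.~Kleiner \cite{bk}), for geometrically finite groups of $\HH^n$ \cite{ka}, and for $k=n$ (see \cite{pes}). In $\HH^n$, G.~Carron \cite{ca} proved it without geometric finiteness for real classes of degree $k>(n+1)/2$ which are detected by $L^2$ harmonic forms. See also P.~Li and J.~Wang \cite{liw} for codimension one.

(iii) The lower curvature bound, automatic in Theorem \ref{bcg}, is used throughout our proofs. We do not treat general $CAT(-1)$ spaces.
\end{rem}

The cohomological dimension may exceed the homological dimension by one, and then no cycle detects it. Nevertheless it obeys the same bound.

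\begin{theorem}\label{cohom}
Let $C$ be a discrete torsion free group of isometries of $\X$, with $k=\cd(C,\Pi)\ge2$. Then $\delta(C)\ge k-1$. If $k\ge3$, or if $C$ is finitely generated, equality holds if and only if $C$ is a $k$-lattice.
\end{theorem}

In the one remaining case, rigidity is false.

\begin{theorem}\label{example}
There is an infinitely generated discrete torsion free group $C$ of isometries of $\HH^3$, without parabolic elements, such that $\cd(C)=2$ and $\delta(C)=1$.
\end{theorem}

Theorem \ref{cohom} gives both parts of Conjecture 1.4 of \cite{ka}.

\begin{cor}[Kapovich's conjecture]\label{kap}
Let $\Gamma$ be a finitely generated discrete group of isometries of $\HH^n$. Let $d+1$ be its virtual cohomological dimension, over any commutative ring, relative to its cusps of rank at least $2$. Then $d\le\delta(\Gamma)$. In case of equality, $\Gamma$ is geometrically finite and its limit set is a round $d$-sphere.
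\end{cor}

The inequality for $\cd$ was known for pairs of finite type \cite{ka}, and when the total mass of the Patterson measures grows subexponentially \cite{cmw}. B.~Liu and S.~Wang \cite{lw2} recently proved that finitely generated torsion free discrete groups with $\delta<1$ are free, in any proper $CAT(-1)$ space; see also \cite{ho}. P.~Pankka and J.~Souto \cite{ps} proved that torsion free Kleinian groups are free when the whole limit set has Hausdorff dimension less than $1$. They also constructed nonfree, locally free groups for which this dimension is arbitrarily close to $1$.

We now return to splittings. The following extension of Theorem \ref{bcg} applies to amalgamated products and to $HNN$ extensions. By Selberg's lemma it covers all lattices of $PO(n,1)$, $n\geq 3$.

\begin{theorem}\label{tree}
Let $\Gamma$ be a virtually torsion free discrete group of isometries of $\X$ of finite covolume, $n\ge3$. Suppose that $\Gamma$ acts minimally on a simplicial tree $\mathcal T$, with no inversion and no fixed vertex, and let $C$ be the stabilizer of an edge. Then $\delta(C)\ge n-2$, with equality if and only if $C$ is an $(n-1)$-lattice.

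In the equality case, let $\tilde Z\cong\HH^{n-1}$ be the hypersurface preserved by $C$. Its translates under $\Gamma$ are pairwise equal or disjoint, and $C$ is the stabilizer in $\Gamma$ of a half-space bounded by $\tilde Z$. Suppose moreover that there is one orbit of edges. Then $\mathcal T$ is the tree dual to $\Gamma\tilde Z$ if no element of $\Gamma$ exchanges the sides of $\tilde Z$, and is its barycentric subdivision otherwise.
\end{theorem}

Thus, for $\Gamma$ torsion free, an extremal splitting is obtained by cutting $\X/\Gamma$ along an embedded totally geodesic hypersurface of finite volume. If the hypersurface is one-sided, one cuts along the boundary of its tubular neighbourhood.

Here is the plan of the proofs. As in \cite{bcg} and \cite{ka}, we use a map $F$ of $\X/C$, homotopic to the identity, which does not increase $k$-volumes when $\delta(C)\le k-1$. The difficulty in the equality case is that a minimizing sequence of cycles might leave every compact set. Our main observation is that this is prevented by the strict contraction of $(k+1)$-volumes. Two homologous $k$-cycles of bounded volume bound a chain of bounded volume. If they were far apart, this chain would have a narrow neck between them, and cutting it there would kill the class. A minimizing sequence therefore has a nonzero limit. The first variation of this limit along gradients of Busemann functions shows that its support is totally geodesic and hyperbolic. No regularity theory is needed.

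For Theorem \ref{cohom} we must show that a certain flat module is projective. By a theorem of M.~Raynaud and L.~Gruson, it is enough to fill $(k-1)$-cycles inside a compact set which does not depend on the coefficients. Far from the cycle, iterating $F$ concentrates any filling where the Jacobian of $F$ is almost $1$. This region retracts into a fixed $k$-manifold, and a top-dimensional chain in a manifold can only be a sum of whole components. This gives the required compact set.

\section{Essential cycles}

In Sections 2 to 6, $C$ is discrete and torsion free, $M=\X/C$ and $\delta=\delta(C)$. An elementary group has no relative homology or cohomology in degrees at least $2$, so we assume that $C$ is nonelementary. Then $\delta>0$, and $C$ acts minimally on its limit set $\Lambda_C$.

Let $r$ be the distance to a base point of $M$, and let $\mathcal U_\rho(\cdot)$ denote the closed $\rho$-neighbourhood. Let $\ell(x)$ be the length of a shortest noncontractible loop at $x$. The function $\ell$ is $2$-Lipschitz, and we put $M_t=\{\ell<t\}$.

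Fix $\epsilon\in(0,1)$ smaller than the Margulis constant. We recall the structure of $M_\epsilon$, cf.\ \cite{bo2}. Each component lifts to a union of convex sets $\{x\mid d(x,\gamma x)<\epsilon\}$, where $\gamma\ne1$ runs through a maximal elementary subgroup. Finitely many nonempty such sets always meet, so the component is aspherical. It is either a \emph{tube}, which is bounded and has a cyclic loxodromic fundamental group, or a \emph{cusp}. The cusps correspond to the elements of $\Pi$. These groups are finitely generated and virtually nilpotent \cite{bo1}, hence are fundamental groups of closed aspherical manifolds of dimension between $1$ and $n-1$.

If $P$ is the union of the cusps, then
\begin{equation}\label{thin}
H_j(C,\Pi;V)=H_j(M,P;V),\qquad H_j(M_\epsilon,P;V)=\bigoplus_{\rm tubes}H_j(\ZZ;V).
\end{equation}
The relative homology and cohomology vanish in degrees greater than $n$, so we fix $k$ with $2\le k\le n$. By \eqref{thin}, $H_k(M,P;V)$ injects into $H_k(M,M_\epsilon;V)$.

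Chains are finite singular chains, that is, elements of $C_*(\X)\otimes_{\ZZ C}V$. Following \cite{ka}, we measure them without regard to their coefficients. Let $G_p$ be the bundle of unoriented tangent $p$-planes of $M$. A $C^1$ simplex $\sigma$ of dimension $p$ defines a measure on $G_p$, the image of $\Jac\sigma(y)\,dy$ under $y\mapsto\operatorname{Im}D\sigma(y)$. For a $C^1$ chain $T$, let $|T|$ be the sum of these measures over the simplices which have a nonzero coefficient in $T$. Let $\vol(T,\Omega)$ be the mass of $|T|$ above $\Omega\subset M$, and let $\vol T=\vol(T,M)$.

The total mass of a measure $W$ on $G_p$ is denoted by $\|W\|$. For a $C^1$ local diffeomorphism $\psi$ of $M$, we define $\psi_\#W$ by
$$
\int\varphi\,d\psi_\#W=\int\varphi(D\psi(E))\,\Jac_E\psi\;dW(E),
$$
where $\Jac_E\psi>0$ is the volume distortion of $D\psi$ on $E$. We have $|T+T'|\le|T|+|T'|$ and $|\psi T|\le\psi_\#|T|$.

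\begin{definition}
A $C^1$ local diffeomorphism $\psi$ of $M$ is \emph{admissible} if it is joined to the identity by a $C^1$ homotopy $M\times[0,1]\to M$ with bounded differential. A sequence of chains is \emph{cuspidal} if, for every $t>0$, all but finitely many of its terms are supported in $P\cap M_t$.
\end{definition}

Admissible maps are closed under composition. Let $\Delta_\psi$ be the prism operator of the homotopy. For some constant $L_\psi$ we have
$$
\partial\Delta_\psi+\Delta_\psi\partial=\psi-\Id,\qquad \vol\Delta_\psi T\le L_\psi\vol T.
$$
The homotopy increases $\ell$ by at most a bounded factor. Hence $\psi$ and $\Delta_\psi$ take cuspidal sequences to cuspidal sequences.

The next lemma is the extension into the cusps used in \cite{ka}.

\begin{lemma}\label{ext}
Let $T$ be a $C^1$ $k$-chain with $\partial T=z+p$, where $p$ is a $C^1$ cycle in $P$. There are $C^1$ chains $T_j$, a finite measure $W_0$ on $G_k$ and a number $R_0$ such that:

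(i) $T_j-T$ is supported in $P$, and $\partial T_j=z+p_j$ with $(p_j)$ cuspidal;

(ii) $|T_j|\le W_0$ and $\supp T_j\subset\{r\le R_0\}\cup M_{\epsilon/2}$ for all $j$.
\end{lemma}

\begin{proof}
Let $c_s:P\to P$ move each point a distance $s\geq0$ towards the fixed point of its cusp. Since $K_{\tilde g}\le-1$, the map $c_s$ contracts the directions tangent to the horospheres by at least $e^{-s}$. Hence $\ell\circ c_s\to0$ uniformly on compact sets. Moreover, for a simplex $\sigma$ of $p$, the map $(y,s)\mapsto c_s\sigma(y)$ has Jacobian at most $e^{-(k-1)s}\Jac\sigma(y)$, which is integrable in $s$. Add to $T$ the prisms swept out by $p$ during $[0,1],\dots,[j-1,j]$ to obtain $T_j$. Let $W_0$ be the sum of $|T|$ and of the measures of all these prisms.
\end{proof}

\section{Chains of small volume}

In place of the isosystolic inequality used in \cite{bcg}, we need to remove a chain from a thick region in which it has little volume. This is a form of the deformation theorem of Federer and Fleming \cite{ff}, as used in \cite{gr,ka}. We give a proof, by randomly weighted Voronoi cells, which is valid for all coefficients.

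\begin{lemma}\label{deform}
For each $\rho\in(0,\epsilon/10]$ there is $\eta>0$ with the following property. Let $T_a$ be finitely many $C^1$ chains of dimensions between $1$ and $n+1$. Let $\Omega_a\subset M-M_{\epsilon/2}$ be Borel sets with $\sum_a\vol(T_a,\Omega_a)<\eta$. Then, on the complex spanned by the simplices of the $T_a$ and their faces, there are a chain map $\Phi$ and an operator $G$, with values in singular chains, such that $\partial G+G\partial=\Phi-\Id$ and:

(i) $\Phi T$ and $GT$ are supported in $\mathcal U_\rho(\supp T)$ for every $T$;

(ii) $\Phi T_a$ is supported in $\mathcal U_\rho(\supp T_a-\Omega_a)$ for every $a$.
\end{lemma}

\begin{proof}
Put $s=\rho/10$ and let $\{x_i\}$ be a maximal $s$-separated subset of $M$. By the Bishop--Gromov inequality, a point lies in at most $N=N(n,b,s)$ of the closed balls $B_i=\bar B(x_i,2s)$. Choose weights $w_i$ independently and uniformly in $[0,s]$. The closed sets
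$$
Q_i=\{x\mid d(x,x_i)+w_i\le d(x,x_j)+w_j\text{ for all }j\}\subset B_i
$$
cover $M$. For a set $I$ of indices, write $Q_I=\bigcap_{i\in I}Q_i$ and $B_I=\bigcap_{i\in I}B_i$.

Let $p=\dim T_a$ and let $I=\{i_0,\dots,i_p\}$ have $p+1$ elements. If $Q_I$ meets $\supp T_a\cap\Omega_a$, then the vector $(w_{i_j}-w_{i_0})_{j=1}^p$ belongs to the image of $\supp T_a\cap\Omega_a\cap B_I$ under
$$
x\mapsto\big(d(x,x_{i_0})-d(x,x_{i_j})\big)_{j=1}^p .
$$
By the area formula this image has measure at most $2^p\vol(T_a,\Omega_a\cap B_I)$, and the random vector has density at most $s^{-p}$. Summing over $I$ and $a$, the probability that some such meeting occurs is less than $2^N(2/s)^{n+1}\eta$. We choose $\eta$ so that this number is $1$, and fix weights for which no such meeting occurs.

For each $x\in M$ choose a cell $Q_i$ containing $x$ and a shortest path from $x$ to $x_i$. Lifting these paths gives an equivariant map $\lambda:\X\to\X$, not continuous, which moves points by at most $2s$. Let $\sigma$ be a singular simplex of $\X$ with vertices $y_0,\dots,y_p$. For nonempty $J\subset\{0,\dots,p\}$, let $c_J$ be the circumcentre of the set $\{\lambda y_j\mid j\in J\}$. Put
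$$
\Phi_0\sigma=\sum_{\pi}\operatorname{sgn}(\pi)\,[c_{\{\pi(0)\}},c_{\{\pi(0),\pi(1)\}},\dots,c_{\{0,\dots,p\}}],
$$
where $\pi$ runs through the permutations and the brackets denote geodesic simplices. This is the formula of barycentric subdivision, so $\Phi_0$ is an equivariant chain map. If two of the points $\lambda y_j$ coincide, the terms cancel in pairs and $\Phi_0\sigma=0$.

Both $\sigma$ and $\Phi_0\sigma$ lie in the closed convex hull of $\mathcal U_{2s}(\sigma)$. By the acyclic carrier theorem, $\Phi_0$ is equivariantly chain homotopic to the identity within these hulls. Let $\Phi$ be an iterated barycentric subdivision followed by $\Phi_0$. If the subdivided simplices have lifts of diameter at most $s$, we obtain $G$ and (i).

By compactness, we may subdivide so finely that any small simplex of $T_a$ which meets all the $Q_i$, $i\in I$, is within distance $s$ of a point of $Q_I\cap\supp T_a$. Let $\sigma$ be a small simplex of $T_a$ with $\Phi_0\sigma\ne0$. To prove (ii), it suffices to show that $\sigma$ is within distance $s$ of $\supp T_a-\Omega_a$. We may assume that $\sigma$ lies in $\Omega_a$, so that $\ell\ge\epsilon/2>9s$ on $\sigma$. The points $\lambda y_j$ are distinct and at mutual distances at most $5s$, so they project to $p+1$ distinct points $x_i$, $i\in I$. Thus $\sigma$ is within distance $s$ of $Q_I\cap\supp T_a$, which is disjoint from $\Omega_a$.
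\end{proof}

\begin{lemma}\label{split}
Let $Y_1,Y_2\subset M$ be disjoint closed sets and let $U\subset M$ be open. With any coefficients,
$$
H_*(Y_1\cup Y_2\cup U,U)=H_*(Y_1\cup U,U)\oplus H_*(Y_2\cup U,U).
$$
\end{lemma}

\begin{proof}
The sets $Y_1\cup U$ and $Y_2\cup U$ are open in their union, and their intersection is $U$. Apply the Mayer--Vietoris sequence.
\end{proof}

\section{Volume of chains in $\X/C$}

In this section we assume $\delta\le k-1$ and construct the map $F$. It is a discrete step of the natural flow of \cite{cmw}. The potential $f$ and the trace estimate below come from that paper. Taking a discrete step produces an additional quadratic term, which we need in the equality case.

Let $B_\theta$, $\theta\in\partial\X$, be the Busemann functions, normalized at a fixed origin. They are $C^2$, their first two derivatives are continuous in $(x,\theta)$, and
$$
\tilde g-dB_\theta\otimes dB_\theta\le DdB_\theta\le b\,(\tilde g-dB_\theta\otimes dB_\theta),
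$$
cf.\ \cite{hh}. Let $\mu_x=e^{-\delta B_\theta(x)}\mu$ be an equivariant family of Patterson measures of $C$, with support $\Lambda_C$, cf.\ \cite{ro}. Put
$$
f(x)=-\frac1\delta\log\|\mu_x\|,\qquad \nu_x=\frac{\mu_x}{\|\mu_x\|},
$$
$$
h=\int dB_\theta\otimes dB_\theta\,d\nu_x,\qquad q=\int(DdB_\theta+dB_\theta\otimes dB_\theta-\tilde g)\,d\nu_x .
$$
The function $f$ and the forms $h,q$ descend to $M$. The forms are nonnegative and bounded, and $\tr h=1$. Differentiation gives
\begin{equation}\label{hess}
df=\int dB_\theta\,d\nu_x,\qquad Ddf=\tilde g-(\delta+1)h+\delta\,df\otimes df+q .
\end{equation}
It also shows that $h$ is $C^1$ with bounded covariant derivative.

For a $p$-plane $E$, let $e(E)=\tr_EDdf$. The Cauchy--Schwarz inequality gives $|df_{|E^\perp}|^2\le\tr_{E^\perp}h$. Hence, by \eqref{hess},
\begin{equation}\label{trace}
e(E)\ge(p-1-\delta)+\tr_{E^\perp}h+\delta|df|^2+\tr_Eq .
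\end{equation}
For $p\ge k$ all four terms are nonnegative.

We identify symmetric forms with endomorphisms, use the Hilbert--Schmidt norm, and write $\pi_E$ for the orthogonal projector onto $E$. Define a bounded Lipschitz function $u$ on $M$ by $u=1$ if $\delta<k-1$, and by
$$
u(x)=|df_x|+\min_{\dim E=k}\Big|h_x-\frac1k\pi_E\Big|\qquad\text{if }\delta=k-1 .
$$

\begin{lemma}\label{jac}
For $\tau>0$ small enough, the map $F(x)=\exp_x(-\tau\nabla f)$ is admissible, and there is $c\in(0,1)$ such that:

(i) $\Jac_EF\le1-c$ for every $(k+1)$-plane $E$;

(ii) $\Jac_EF\le1-c\,u(x)^2$ for every $k$-plane $E\subset T_xM$;

(iii) if $\Jac_EF=1$ for a $k$-plane $E\subset T_xM$, then $df_x=0$, $h_x=\frac1k\pi_E$ and $\tr_Eq=0$.
\end{lemma}

\begin{proof}
The implied constants below depend only on $n$, $b$ and $\delta$. We have $DF(v)=J(1)$, where $J$ is the Jacobi field along $t\mapsto\exp_x(-t\tau\nabla f)$ with $J(0)=v$ and $J'(0)=-\tau\,Ddf(v)$. Since $|J''|\le b^2\tau^2|df|^2|J|$, we get, after parallel transport,
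$$
DF=\Id-\tau\,Ddf+O(\tau^2|df|^2).
$$
So $F$ is a local diffeomorphism for small $\tau$. The same estimate shows that the geodesic homotopy has bounded differential.

Let $E$ have dimension $k$ or $k+1$, and write $e=e(E)$. Let $a$ and $a'$ be the $E\times E$ and $E^\perp\times E$ blocks of $Ddf$. The off-diagonal block of a nonnegative form $Q$ has squared norm at most $\tr_EQ\cdot\tr_{E^\perp}Q$. We apply this to $h$, $q$ and $df\otimes df$. By \eqref{trace}, we obtain $|a'|^2=O(e)$, and also $|df|^2=O(e)$. The Gram matrix of $DF_{|E}$ is therefore $(\Id-\tau a)^2+O(\tau^2e)$. As $\log(1-t)\le-t-t^2/4$ for $|t|\le1/2$, we find, for $\tau$ small,
\begin{equation}\label{logjac}
\log\Jac_EF\le-\tau e-\frac{\tau^2}4|a|^2+O(\tau^2e)\le-\frac\tau2e-\frac{\tau^2}4|a|^2 .
\end{equation}

If $\dim E=k+1$, then $e\ge1$, which proves (i). If $\dim E=k$ and $\delta<k-1$, then $e\ge k-1-\delta>0$, so (ii) holds and (iii) is empty.

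Finally let $\dim E=k=\delta+1$. By \eqref{hess} and \eqref{trace}, the $E\times E$ block of $h-\frac1k\pi_E$ is $-a/k+O(e)$, and the other blocks have squared norm $O(e)$. Hence
$$
|df|^2+\Big|h-\frac1k\pi_E\Big|^2+\tr_Eq=O(e+|a|^2).
$$
Since $e$ and $a$ are bounded, (ii) and (iii) follow from \eqref{logjac}.
\end{proof}

We fix such a $\tau$ and put $\Sigma_m=\sum_{i=0}^{m-1}F^i\Delta_F$, so that
$$
\partial\Sigma_m+\Sigma_m\partial=F^m-\Id .
$$

\begin{cor}\label{sum}
There is a constant $c_1$ such that, for every $C^1$ $k$-chain $T$, every $m$ and every finite measure $W$ on $G_k$,
$$
\vol\Sigma_mT\le c_1\vol T,\qquad \sum_{i\ge0}\int u^2\,dF^i_\#W\le c_1\|W\| .
$$
\end{cor}

\begin{proof}
The first inequality follows from Lemma \ref{jac} (i) by summing a geometric series. For the second, sum the inequalities $c\int u^2\,dF^i_\#W\le\|F^i_\#W\|-\|F^{i+1}_\#W\|$ given by (ii).
\end{proof}

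\section{Proof of Theorem \ref{hom}}

Assume $\delta\le k-1$. Let $T$ be a $C^1$ chain representing a nonzero class $\alpha\in H_k(M,P;V)$. Lemma \ref{ext}, with $z=0$, gives representatives $T_j$ of $\alpha$, a measure $W_0$ and a radius $R_0$.

\subsection{Proof of the inequality}

We show that a definite amount of volume stays in a fixed compact set. The filling used in the proof is the one behind the linear isoperimetric inequalities of \cite{lw1,cmw}.

\begin{prop}\label{noescape}
There are $R_1$ and $\eta>0$ such that, for every admissible $\psi$ with $\|\psi_\#W_0\|\le\|W_0\|$, the measure $\psi_\#W_0$ has mass at least $\eta/2$ above $\{r\le R_1\}$.
\end{prop}

\begin{proof}
Let $\eta$ be given by Lemma \ref{deform} for $\rho=\epsilon/10$. Put $v=2c_1\|W_0\|+1$, choose an integer $J>2v/\eta$, and let $R_1=R_0+J$. Suppose that $\psi$ violates the conclusion, and consider the $(k+1)$-chains
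$$
S_j=\Sigma_mT_j+F^m\Delta_\psi T_j-\Sigma_m\psi T_j .
$$
By Lemma \ref{jac} (i), we can fix $m$ so that the middle term has volume at most $1$ for all $j$. Then $\vol S_j\le v$ by Corollary \ref{sum}. Moreover
$$
\partial S_j=\psi T_j-T_j-(\Sigma_mp_j+F^m\Delta_\psi p_j-\Sigma_m\psi p_j).
$$
The terms in parentheses form a cuspidal sequence. We fix $j$ so that this term is supported in $M_{\epsilon/2}$.

For one of the values $R=R_0,\dots,R_1-1$, the chain $S_j$ has volume less than $\eta/2$ in $\{R<r<R+1\}$. We apply Lemma \ref{deform} to the chains $S_j$, $\psi T_j$, $T_j$ and to the sets
$$
\{R<r<R+1\}-M_{\epsilon/2},\qquad \{r\le R_1\}-M_{\epsilon/2},\qquad \emptyset .
$$
Let $Y_1=\{r\le R+\rho\}$ and $Y_2=\{r\ge R+1-\rho\}$. The chains $\Phi S_j$, $\Phi\psi T_j$ and $\Phi T_j$ are supported in $Y_1\cup Y_2\cup M_\epsilon$, $Y_2\cup M_\epsilon$ and $Y_1\cup M_\epsilon$ respectively. Thus $\Phi T_j$ and $\Phi\psi T_j$ have the same class in $H_k(Y_1\cup Y_2\cup M_\epsilon,M_\epsilon;V)$. This class lies in both summands of Lemma \ref{split}, so it is zero. Hence $\alpha$ vanishes in $H_k(M,M_\epsilon;V)$, which contradicts the injectivity noted after \eqref{thin}.
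\end{proof}

If $\delta<k-1$, then $\|F^m_\#W_0\|\to0$ by Lemma \ref{jac} (ii), which contradicts Proposition \ref{noescape}. This proves the inequality.

\subsection{Proof of the equality case}

We now assume $\delta=k-1$, and show in four steps that $C$ is a $k$-lattice. The converse is clear.

\medskip\noindent
{\bf Step 1: There is a nonzero stationary measure on which $\Jac F=1$.}

Let $v_0$ be the infimum of $\|\psi_\#W_0\|$ over all admissible $\psi$. Choose a minimizing sequence $W_i=(\psi_i)_\#W_0$, $i\geq1$, with $\|W_i\|\le\|W_0\|$. A subsequence converges, against compactly supported continuous functions, to a finite measure $W$ on $G_k$. By Proposition \ref{noescape}, $W\neq0$.

The continuous function $1-\Jac_EF$ is nonnegative. Since $F\circ\psi_i$ is admissible,
$$
\int(1-\Jac_EF)\,dW_i\le\|W_i\|-v_0\longrightarrow0 .
$$
Hence $\Jac_EF=1$ on the support of $W$.

Let $\xi$ be a smooth compactly supported vector field on $M$, with flow $\chi_t$. The map $\chi_t$ is admissible and $\Jac_E\chi_t-1$ has compact support. In the same way we obtain $\int(\Jac_E\chi_t-1)\,dW\ge0$ for all $t\in\mathbb R$. Differentiating at $t=0$ gives
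\begin{equation}\label{stat}
\int\tr_E(\nabla\xi)\,dW(E)=0 .
\end{equation}
In other words, $W$ is a stationary varifold \cite{al}. By approximation and a partition of unity, \eqref{stat} holds for the lift of $W$ to $\X$ and all compactly supported $C^1$ vector fields on $\X$.

Let $\mathfrak m$ be the projection of this lift to a measure on $\X$. Its support $\tilde Z$ is closed, nonempty and $C$-invariant. By Lemma \ref{jac} (iii), above $x\in\tilde Z$ the support of the lift consists of a single plane $E_x$, and
\begin{equation}\label{eq}
df_x=0,\qquad h_x=\tfrac1k\pi_{E_x},\qquad \tr_{E_x}q=0 .
\end{equation}
Recall that $\nu_x$ has support $\Lambda_C$. By continuity in $\theta$, the vectors $\nabla B_\theta(x)$, $\theta\in\Lambda_C$, therefore lie in $E_x$ and span it. For the same reason,
\begin{equation}\label{umb}
DdB_\theta=\tilde g-dB_\theta\otimes dB_\theta\quad\text{on }E_x,\qquad x\in\tilde Z,\ \theta\in\Lambda_C .
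\end{equation}

\medskip\noindent
{\bf Step 2: The set $\tilde Z$ is a $k$-dimensional submanifold.}

Fix $\theta\in\Lambda_C$ and let $\beta^\theta_t$ be the flow of $\nabla B_\theta$. We apply \eqref{stat} to $\zeta\nabla B_\theta$, with $\zeta\in C^1_c(\X)$. By \eqref{umb},
$$
\int\big(d\zeta(\nabla B_\theta)+(k-1)\zeta\big)\,d\mathfrak m=0 .
$$
Replacing $\zeta$ by $\zeta\circ\beta_t^\theta$ gives a differential equation in $t$, whose solution is
$$
\int\zeta\circ\beta^\theta_t\,d\mathfrak m=e^{-(k-1)t}\int\zeta\,d\mathfrak m .
$$
Hence $\tilde Z$ is invariant under $\beta^\theta_t$ for all $t\in\mathbb R$.

Let $x\in\tilde Z$. Extend a basis of $E_x^\perp$ to smooth vector fields $\xi_1,\dots,\xi_{n-k}$. By \eqref{hess} and \eqref{eq}, $Ddf\ge\tilde g$ on $E_x^\perp$. So the equations $df(\xi_i)=0$ define near $x$ a $C^1$ submanifold of dimension $k$, which contains $\tilde Z$ near $x$.

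On the other hand, choose $\theta_1,\dots,\theta_k\in\Lambda_C$ such that the $\nabla B_{\theta_i}(x)$ form a basis of $E_x$. The map
$$
(t_1,\dots,t_k)\mapsto\beta^{\theta_1}_{t_1}\circ\dots\circ\beta^{\theta_k}_{t_k}(x)
$$
takes values in $\tilde Z$ and is an immersion at $0$. Its image thus contains a neighbourhood of $x$ in the above submanifold. It follows that $\tilde Z$ is a $C^1$ submanifold with $T_x\tilde Z=E_x$.

\medskip\noindent
{\bf Step 3: The limit set is a sphere.}

For $x\in\tilde Z$, let $E_x(\infty)$ be the topological $(k-1)$-sphere formed by the endpoints of the geodesics tangent to $E_x$. We know that $\Lambda_C\subset E_x(\infty)$, and we claim that equality holds.

Every accumulation point of $\tilde Z$ in $\partial\X$ lies in $\Lambda_C$. Indeed, if $y$ tends to a point of $\partial\X-\Lambda_C$, the visual diameter of $\Lambda_C$ seen from $y$ tends to $0$. Then $|df_y|\to1$ by \eqref{hess}, whereas $df=0$ on $\tilde Z$.

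Fix $\theta\in\Lambda_C$. The set $\tilde Z\cap\{B_\theta=B_\theta(x)\}$ is a $(k-1)$-manifold. The map $y\mapsto\lim_{t\to+\infty}\beta_t^\theta(y)$ sends it continuously and injectively into $\Lambda_C$. By invariance of domain, $\Lambda_C$ has nonempty interior in $E_x(\infty)$. By invariance of domain again, this interior is $C$-invariant. By minimality it is all of $\Lambda_C$. As $k\ge2$, the sphere $E_x(\infty)$ is connected, and the claim follows.

\medskip\noindent
{\bf Step 4: Conclusion.}

By Step 3, every geodesic tangent to $\tilde Z$ is an orbit of one of the flows $\beta^\theta$, $\theta\in\Lambda_C$, and so lies in $\tilde Z$. Hence the component of $\tilde Z$ through any point $x$ is $\exp_x(E_x)$. It is smooth, complete and totally geodesic, with boundary $\Lambda_C$. It is thus the union of the geodesics with both ends in $\Lambda_C$, and so $\tilde Z$ is connected.

Let $v\in E_x$ be orthogonal to $\nabla B_\theta$, $\theta\in\Lambda_C$. By \eqref{umb}, the Jacobi field $J(t)=D\beta^\theta_t(v)$ satisfies $J'=J$, hence $J''=J$. Every unit vector of $E_x$ is of the form $\nabla B_\theta(x)$, so $\tilde Z$ has constant curvature $-1$.

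Finally, \eqref{stat} gives $\int\operatorname{div}\xi\,d\mathfrak m=0$ for every compactly supported vector field $\xi$ of $\tilde Z$. So $\mathfrak m$ is a positive constant multiple of the volume of $\tilde Z$. Since $W$ is finite, $\tilde Z/C$ has finite volume. $\Box$

\section{Proof of Theorem \ref{cohom} and Corollary \ref{kap}}

For a family $(V_i)$ of $\ZZ C$-modules, consider the natural map
\begin{equation}\label{prod}
H_{k-1}\Big(C,\Pi;\prod_iV_i\Big)\longrightarrow\prod_iH_{k-1}(C,\Pi;V_i).
\end{equation}

\begin{lemma}\label{alg}
Suppose that $H_k(C,\Pi;V)=0$ for all $V$, and that \eqref{prod} is injective for all families. Then $\cd(C,\Pi)\le k-1$.
\end{lemma}

\begin{proof}
We use the following theorem of Raynaud and Gruson \cite[Part II, 2.1.5 and 2.2.2]{rg}: a countably generated flat module $Q$ is projective if $Q\otimes\prod V_i\to\prod(Q\otimes V_i)$ is injective for all families. This is the Mittag-Leffler condition.

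Take a countable CW pair homotopy equivalent to $(M,P)$, and let $D_*$ be the relative cellular chain complex of its universal cover. The $D_j$ are countably generated free $\ZZ C$-modules. The components of the preimage of $P$ are contractible, so $D_*$ is exact in degrees at least $2$. Thus $\dots\to D_k\to D_{k-1}$ is a free resolution of $Q=D_{k-1}/\partial D_k$, and
$$
\operatorname{Tor}_1(Q,V)=H_k(C,\Pi;V),\qquad \operatorname{Ext}^j(Q,V)=H^{k-1+j}(C,\Pi;V)\quad(j\ge1).
$$
So $Q$ is flat, and it suffices to verify the Mittag-Leffler condition.

An element of the kernel of $Q\otimes\prod V_i\to\prod(Q\otimes V_i)$ is represented by a chain $z\in D_{k-1}\otimes\prod V_i$ all of whose components are boundaries. Then $z$ is a cycle, because $D_{k-2}$ is free. It is a boundary because \eqref{prod} is injective.
\end{proof}

We next describe the region where $F$ almost preserves some $k$-volume.

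\begin{lemma}\label{retract}
Assume $\delta\le k-1$. There are a $C^1$ submanifold $N\subset M$ of dimension $k$ without boundary, a subset $N_0\subset N$ closed in $M$, a number $\kappa>0$ and a continuous map $\Theta:M\to M$ with the following properties. The map $\Theta$ is homotopic to the identity along paths of length less than $\epsilon/50$, and $\Theta(\{u\le2\kappa\})\subset N_0$. If $\delta<k-1$, then $N$ is empty.
\end{lemma}

\begin{proof}
If $\delta<k-1$, take $\kappa=1/4$ and $\Theta=\Id$. Let $\delta=k-1$, and let $\kappa_0\le1/(4k)$. On $\{u<\kappa_0\}$, the form $h$ has $k$ eigenvalues within $\kappa_0$ of $1/k$, and its other eigenvalues are less than $\kappa_0$. Let $\pi^\perp$ be the spectral projector associated with the latter. It is $C^1$, and its derivative is bounded independently of $\kappa_0$.

Put $\xi=\pi^\perp\nabla f$. We have $Ddf\ge\tilde g-kh$ and $|df|<\kappa_0$. Hence, if $\kappa_0$ is small enough, every $v\in\operatorname{Im}\pi^\perp$ satisfies
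$$
\langle\nabla_v\xi,v\rangle=Ddf(v,v)+\langle(\nabla_v\pi^\perp)\nabla f,v\rangle\ge\tfrac12|v|^2 .
$$
So $\xi$, as a section of the bundle $\operatorname{Im}\pi^\perp$ of rank $n-k$, is transverse to the zero section. Let $N$ be its zero set, and let $N_0=N\cap\{u\le\kappa_0/2\}$.

The same inequality shows that $|\xi|$ decreases at least as fast as $e^{-t/2}$ along the flow of $-\xi$. The trajectory from $x$ therefore has length at most $2|\xi(x)|\le2u(x)$. Recall that $u$ is Lipschitz. For $\kappa$ small, the trajectories starting in $\{u<4\kappa\}$ thus have length less than $\epsilon/50$, stay in $\{u\le\kappa_0/2\}$, and converge uniformly to points of $N_0$. We define $\Theta(x)$ by flowing for a time $t(u(x))\in[0,\infty]$, where $t$ is continuous, infinite on $[0,2\kappa]$ and zero on $[3\kappa,\infty)$.
\end{proof}

\begin{prop}\label{ml}
Let $V=\prod V_i$. The map \eqref{prod} is injective in each of the following cases:

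(a) $\delta<k-1$;

(b) $\delta=k-1$, and $H_{k-1}(\langle\gamma\rangle;V)=0$ for every loxodromic $\gamma\in C$.
\end{prop}

\begin{proof}
{\bf Step 1: Reduction to an absolute cycle.}
Each cusp has the homotopy type of a finite complex, so its homology commutes with products of coefficients. Hence $H_{k-2}(P;V)\to\prod H_{k-2}(P;V_i)$ is injective. A class in the kernel of \eqref{prod} therefore has zero boundary in $H_{k-2}(P;V)$, and is represented by an absolute $C^1$ cycle $z$. Its components $z_i$ are boundaries modulo $P$. We must show that $z$ is one too.

\medskip\noindent
{\bf Step 2: Far from $z$, the fillings can be put in $N_0$.}
Choose $\rho<\epsilon/50$ with $\rho\operatorname{Lip}(u)\le\kappa$, and let $\eta$ be given by Lemma \ref{deform}. Put $\omega=\sum_{j\ge0}F^j_\#|\Delta_Fz|$. We have $|\Sigma_mz_i|\le\omega$ for all $m$ and $i$, and $\int u^2d\omega<\infty$ by Corollary \ref{sum}. We can thus choose $R$, \emph{independent of $i$}, such that $\supp z\subset\{r\le R\}$ and
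$$
\int_{r>R}u^2\,d\omega<\eta\kappa^2/2 .
$$
Let $A=\{r\le R\}\cup M_{\epsilon/2}$, and let $A_t$ be its open neighbourhood of radius $t\epsilon/20$. With $K=\{r\le R+1\}$ and $M'=M_{4\epsilon/5}$, we have $A_3\subset K\cup M'$.

Fix $i$. We apply Lemma \ref{ext} to a $C^1$ filling of $z_i$ modulo $P$, and obtain $T_j$, $p_j$ and $W_0$. By Corollary \ref{sum} there is $m$ with $\int u^2dF^m_\#W_0<\eta\kappa^2/2$. We then choose $j$ so that $p=F^mp_j$ is supported in $P\cap M_{\epsilon/2}$. The chain $T'=F^mT_j-\Sigma_mz_i$ has boundary $z_i+p$, and has volume less than $\eta$ in $\{u\ge\kappa\}-A$.

By Lemma \ref{deform}, the chain $\Phi T'-G\partial T'$ has the same boundary and is supported in $\mathcal U_\rho(A)\cup\{u\le2\kappa\}$. We apply $\Theta$ to it, and restore the boundary by subtracting the prism over $z_i+p$. The result is a chain $T$ with
\begin{equation}\label{fill}
\partial T=z_i+p,\qquad \supp T\subset A_1\cup N_0 .
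\end{equation}

\medskip\noindent
{\bf Step 3: A compact set independent of $i$.}
Let $U=P$ in case (a) and $U=M_\epsilon$ in case (b), and put $U'=U\cap M'$. We claim that there is a compact set $K'\supset K$ such that, for every $i$,
\begin{equation}\label{unif}
[z_i]=0\quad\text{in }H_{k-1}(K'\cup U',U';V_i).
\end{equation}

In case (a), $T$ is supported in $K\cup M'$. The compact set $K\cap\overline{M'}$ meets only finitely many tubes. Let $K'$ be the union of $K$ and of their closures. The intersection of any other tube with $M'$ is open and closed in $K\cup M'$, and is disjoint from the support of $\partial T$. The part of $T$ which it contains is a cycle and can be discarded. This gives \eqref{unif}.

In case (b), let $N'=N-\overline{A_2}$. The compact subset $(K\cap N_0)-A_3$ of the manifold $N'$ meets only finitely many components of $N'$, which we call \emph{near}. Let $K'$ be the union of $K$ and of the closures of those near components which are bounded. This set does not depend on $i$.

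By \eqref{fill}, a fine subdivision of $T$ is the sum of a chain in $A_2$ and of a chain $T_N$ in $N_0$ whose boundary lies in $A_2$. At each $x\in N-A_2$, the chain $T_N$ has a local class in $H_k(N,N-\{x\};V_i)$, and this class is locally constant in $x$. The set $Z$ where it is nonzero is therefore open and closed in $N-A_2$. It lies in $\supp T_N$, so it is a compact subset of $N_0$.

We now use a standard fact: if $Y$ is closed in the $k$-manifold $N$, a class in $H_k(N,N-Y;V_i)$ which vanishes at every point of $Y$ is zero. See \cite[VI.7.8]{br}, whose proof is unchanged for local coefficients. Taking $Y=N-(A_2\cup Z)$, we may replace $T_N$ by a chain with the same boundary supported in $A_2\cup Z$. Thus $z_i+p$ bounds in $A_2\cup Z$.

The set $Z\cap N'$ is a union of bounded components of $N'$. Write $Z-A_3=Z_1\sqcup Z_2$, where $Z_1$ is the part lying in near components. Both sets are compact, $Z_1\subset K'$, and $Z_2\cap K=\emptyset$. Moreover
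$$
A_2\cup Z\subset(K\cup Z_1)\cup Z_2\cup M' .
$$
Lemma \ref{split}, applied to $K\cup Z_1$, $Z_2$ and $M'$, now gives \eqref{unif}.

\medskip\noindent
{\bf Step 4: Conclusion.}
Let $K''=\mathcal U_1(K')$. Subdivide the fillings given by \eqref{unif} and discard the simplices which miss $K'$. This shows that each $z_i$ is null homologous in the compact pair $(K'',K''\cap\overline{U'})$. Since $\overline{U'}\subset U$, this pair lies in a pair of finite polyhedra contained in $(M,U)$. The homology of a finite pair commutes with products of coefficients, so $[z]=0$ in $H_{k-1}(M,U;V)$.

This ends the proof in case (a). In case (b), the hypothesis and \eqref{thin} show that $H_{k-1}(M,P;V)$ injects into $H_{k-1}(M,M_\epsilon;V)$, and we conclude in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cohom}]
Let $k=\cd(C,\Pi)\ge2$. Suppose that $\delta\le k-1$ and that $C$ is not a $k$-lattice. By Theorem \ref{hom},
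\begin{equation}\label{van}
H_j(C,\Pi;V)=0\quad\text{for all }j\ge k\text{ and all }V .
\end{equation}
If $\delta<k-1$, or if $k\ge3$, Proposition \ref{ml} applies to every family. Lemma \ref{alg} then gives $\cd(C,\Pi)\le k-1$, a contradiction.

There remains the case where $k=2$, $\delta=1$ and $C$ is finitely generated. Let $V$ be any product of copies of $\ZZ C$. For $\gamma\ne1$ we have $H_1(\langle\gamma\rangle;V)=V^\gamma=0$, so \eqref{prod} is injective for this family. The homology of each cusp commutes with products, so $H_j(P;V)=0$ for $j\ge1$. Hence $H_j(C;V)$ injects into $H_j(C,\Pi;V)$ for $j\ge1$. For $j\ge2$ it vanishes by \eqref{van}. For $j=1$ it also vanishes, since its injection into $\prod H_1(C,\Pi;\ZZ C)$ factors through $\prod H_1(C;\ZZ C)=0$.

By the criterion of Bieri and Eckmann \cite{be1}, a finitely generated group with $H_j(C;\prod\ZZ C)=0$ for all $j\ge1$ and all products is of type $FP_\infty$. In particular the groups $H_j(C;\FF_2)$ are finite, and the homology of $C$ commutes with products.

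By \eqref{van}, $H_j(P;\FF_2)$ injects into $H_j(C;\FF_2)$ for $j\ge1$. Each cusp contributes a nonzero fundamental class in some degree between $1$ and $n-1$. So there are finitely many cusps, and the homology of $P$ commutes with products as well. By the five lemma, \eqref{prod} is bijective for every family. Lemma \ref{alg} again gives a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kap}]
Let $C\subset\Gamma$ be torsion free of finite index, and let $\Pi'\subset\Pi$ consist of its cusps of rank at least $2$. The other elements of $\Pi$ are infinite cyclic, so $H^j(C,\Pi;V)\to H^j(C,\Pi';V)$ is onto for $j\ge2$. If $d\ge1$, it follows that
$$
d+1\le\cd(C,\Pi)\le\delta(\Gamma)+1 .
$$
In case of equality $C$ is a $(d+1)$-lattice, which gives the conclusion. If $d\le0$ the inequality is trivial. Equality then means $d=\delta(\Gamma)=0$, so that $C$ is cyclic loxodromic and its limit set is a $0$-sphere.
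\end{proof}

\section{Proof of Theorem \ref{tree}}

Let $\Gamma'\subset\Gamma$ be torsion free of finite index. Remove from $\X$ an invariant family of open horoballs with disjoint closures, centred at the parabolic points of $\Gamma$. We obtain a connected manifold $X_0$ on which $\Gamma$ acts cocompactly.

Let $G$ be a subgroup of $\Gamma'$, with parabolic family $\Pi_G$. The stabilizers of the horoballs in $G$ are trivial or maximal parabolic, and the trivial ones do not affect relative homology in degrees at least $2$. By excision and Lefschetz duality,
\begin{equation}\label{dual}
H_{n-1}(G,\Pi_G;\FF_2)=H_{n-1}(X_0/G,\partial X_0/G;\FF_2)=H^1_c(X_0/G;\FF_2).
\end{equation}
If $X_0/G$ has at least $m$ ends, this space has dimension at least $m-1$. The ends of $X_0/G$ are those of the quotient by $G$ of a Cayley graph of $\Gamma$.

\medskip\noindent
{\bf The inequality and its equality case.}
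Let $e$ be the edge with stabilizer $C$, let $\mathcal T^\pm$ be the two half-trees which it bounds, and fix a vertex $v$. Put $\Gamma^\pm=\{\gamma\mid\gamma v\in\mathcal T^\pm\}$. If an edge $(\gamma,\gamma s)$ of the Cayley graph joins $\Gamma^+$ to $\Gamma^-$, then $\gamma^{-1}e\subset[v,sv]$. Such edges therefore form finitely many $C$-orbits.

By minimality, $\mathcal T$ has no leaf and is the convex hull of $\Gamma v$. So both half-trees contain points of $\Gamma v$ arbitrarily far from $e$, and both sets $\Gamma^\pm$ contain infinitely many $C$-orbits. Hence $X_0/G$ has at least two ends whenever $G$ has finite index in $C\cap\Gamma'$.

By \eqref{dual} and Theorem \ref{hom}, $\delta(C)=\delta(G)\ge n-2$. Equality holds exactly when $G$ is a lattice in some $\tilde Z\cong\HH^{n-1}$. In that case $C$ preserves $\Lambda_C=\Lambda_G=\partial\tilde Z$, hence $\tilde Z$, and $C$ is an $(n-1)$-lattice.

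\medskip\noindent
{\bf Half-trees and half-spaces.}
Assume equality, and choose $G$ so that it preserves each half-space $\X^\pm$ bounded by $\tilde Z$. The space \eqref{dual} is then $\FF_2$, so $X_0/G$ has exactly two ends. The map $\tilde Z/G\to\X/\Gamma'$ is proper, because the injectivity radius of $\tilde Z/G$ tends to zero at infinity. In particular the family $\Gamma\tilde Z$ is locally finite.

Choose $o\in\X-\Gamma\tilde Z$, and partition $\Gamma$ according to the side of $\tilde Z$ which contains $\gamma o$. By properness, the edges of the Cayley graph which join the two parts form finitely many $G$-orbits. Each part contains infinitely many $G$-orbits, since $\Lambda_\Gamma=\partial\X$. As there are only two ends, this partition agrees with $\Gamma^\pm$ outside finitely many $G$-orbits, for a suitable labelling.

For a half-tree $\mathcal T'$, let $D(\mathcal T')\subset\partial\X$ be the accumulation set of $\{\gamma o\mid\gamma v\in\mathcal T'\}$. The map $D$ is equivariant and preserves inclusions. A $G$-orbit accumulates only on $\partial\tilde Z$, so $D(\mathcal T^\pm)$ is the closed hemisphere at infinity of $\X^\pm$.

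Any two edges of a tree bound nested half-trees, so $\tilde Z$ and $\gamma\tilde Z$ bound nested hemispheres. If these hypersurfaces meet at a point $x$, the hemispheres seen from $x$ are two nested round hemispheres of the unit sphere of $T_x\X$. They are then equal, and $\gamma\tilde Z=\tilde Z$. Thus distinct translates are disjoint.

The group $C$ preserves $\mathcal T^+$, hence $\X^+$. Conversely, let $\gamma$ preserve $\X^+$. Then $D(\gamma\mathcal T^+)=D(\mathcal T^+)$, so $\gamma\mathcal T^+$ neither contains nor is contained in $\mathcal T^-$. It is therefore nested with $\mathcal T^+$. The lattice $C$ has finite index in the stabilizer of $\tilde Z$, so a positive power of $\gamma$ lies in $C$, and the inclusion cannot be strict. Hence $\gamma\in C$.

\medskip\noindent
{\bf The tree.}
Suppose that there is one orbit of edges. If no element exchanges $\X^+$ and $\X^-$, then $D$ gives a bijection from the half-trees onto the half-spaces bounded by translates of $\tilde Z$. It respects complements and inclusions. So does its inverse, because exactly one of the four possible nestings holds for two distinct edges, and likewise for two disjoint translates. A tree is determined by its half-trees with these relations, so $\mathcal T$ is the dual tree.

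If $\gamma$ exchanges $\X^+$ and $\X^-$, exactly two edges, $e$ and $\gamma e$, correspond to $\tilde Z$, and $\gamma$ exchanges them. Their outer half-trees correspond to opposite hemispheres. An edge between them would also correspond to $\tilde Z$, so they are adjacent. A third edge at their common vertex would give a hemisphere contained in $\partial\tilde Z$, so this vertex has valence two. After erasing the orbit of this vertex, the previous argument applies. $\Box$

\section{Appendix}

We prove Theorem \ref{example}. The group is an infinite version of the books of $I$-bundles with short bindings studied in \cite{cmt}; compare also \cite{ps}.

\medskip\noindent
{\bf The group.}
Let $1\ge l_0\ge l_1\ge\cdots$ be positive numbers, to be chosen, and let $c_i$ be a circle of length $l_i$. For $i\ge1$, let $S_i$ be the hyperbolic pair of pants with a \emph{waist} of length $l_{i-1}$ and two \emph{legs} of length $l_i$. Glue the waist to $c_{i-1}$ and both legs to $c_i$ by isometries, so that $S_i$ becomes a torus with one hole. The resulting $2$-complex $Y$ is aspherical, and
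$$
C=\pi_1Y=\langle a_i,b_i,\ i\ge1\mid a_i=[a_{i+1},b_{i+1}]\rangle .
$$
This group is a strictly increasing union of free groups. It is not free, because $a_1\ne1$ lies in every term of its lower central series. By the Stallings--Swan theorem \cite{sw}, $\cd(C)=2$.

The universal cover of $Y$ is a tree of convex subsets of $\HH^2$, which we call pages. Three pages meet along each line above $c_i$, $i\ge1$. Fix a cyclic order of the pages around each oriented $c_i$. Develop the universal cover into $\HH^3$, with totally geodesic pages meeting at angles $2\pi/3$ in this order. The developing map is equivariant for an isometric action of $C$ on $\HH^3$.

\medskip\noindent
{\bf A distance estimate.}
Let $o$ lie on a line above $c_0$, and suppose that $\gamma\in C$ does not preserve this line. There is a unique path from $o$ to $\gamma o$ of the following form. It crosses $m\ge1$ distinct pages along common perpendiculars of boundary lines, of lengths $d_1,\dots,d_m$. Before, between and after these, it slides along the lines by distances $t_0,\dots,t_m$. By the collar lemma, all $d_j$ are as large as we wish if $l_0$ is small. We claim that then, in $\HH^3$,
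\begin{equation}\label{qg}
d(o,\gamma o)\ge\sum t_j+\sum d_j-6m .
\end{equation}

Let $y_j$ be the midpoint of the $j$-th perpendicular. Put $y_0=o$, $y_{m+1}=\gamma o$ and $d_0=d_{m+1}=0$. Cylindrical coordinates around the $j$-th line give
$$
\cosh d(y_j,y_{j+1})=\cosh\tfrac{d_j}2\cosh\tfrac{d_{j+1}}2\cosh t_j+\tfrac12\sinh\tfrac{d_j}2\sinh\tfrac{d_{j+1}}2 .
$$
Hence $d(y_j,y_{j+1})\ge\frac{d_j}2+t_j+\frac{d_{j+1}}2-\log8$. By the law of cosines, the segments from $y_j$ to $y_{j\pm1}$ then make angles $O(e^{-d_j/2})$ with the two halves of the $j$-th perpendicular. So the broken geodesic $y_0\dots y_{m+1}$ has long sides and angles close to $\pi$. Its length therefore exceeds $d(y_0,y_{m+1})$ by at most $1$ per corner, and \eqref{qg} follows. We fix $l_0$ so that \eqref{qg} holds and all $d_j\ge7$.

\medskip\noindent
{\bf Choice of the lengths.}
Consider a boundary component of $S_i$, of length $l$, and the rays which leave it orthogonally. Each perpendicular of length $d$ issuing from it determines an interval of rays which exit through the same boundary line of the page. This interval has length $2\log\coth(d/2)\ge e^{-d}$. These intervals are disjoint, as in Basmajian's identity \cite{ba}. Summing over the perpendiculars which issue from this component, we get
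\begin{equation}\label{bas}
\sum e^{-d}\le l .
\end{equation}

Let $\beta>0$. We claim that, for $l_{i-1}$ fixed and $l_i$ small enough, the perpendiculars ending on a leg contribute at most $\beta l$ to \eqref{bas}. If the initial component is the waist, reversing the perpendiculars bounds their contribution by $2l_i$.

If it is a leg, we must see that the proportion of rays which exit through the waist tends to $1$. As $l_i\to0$, the surface $S_i$ converges to a surface with one boundary geodesic and two cusps. The rays converge to the geodesics coming out of a cusp. The limit set of this surface has Lebesgue measure zero, so almost all these geodesics cross the waist transversally. Each such crossing persists for small $l_i$, and the claim follows by dominated convergence.

Put $L=4e^6$. We choose $l_1,l_2,\dots$ inductively so that the claim holds with $\beta=1/(64L^2)$.

\medskip\noindent
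{\bf The Poincar\'e series.}
Once the sequence of perpendiculars in $Y$ is given, the sum of $e^{-t}$ over the possible slides on a circle of length $l$ is at most $2/(1-e^{-l})\le4/l$. Give the weight $Le^{-d}/l$ to a perpendicular of length $d$ which starts on a circle of length $l$. Give to a sequence the product of the weights of its terms. By \eqref{qg},
$$
\sum_{\gamma\in C}e^{-d(o,\gamma o)}\le\frac4{l_0}\Big(1+\sum_{m\ge1}w_m\Big),
$$
where $w_m$ is the total weight of the allowed sequences of $m$ perpendiculars leading from $c_0$ to $c_0$.

The \emph{state} of a partial sequence is the boundary component from which the next perpendicular is to start. We give it the value $(8L)^i$ if it belongs to $S_i$. We treat the arrival at $c_0$ as a terminal state of value $1$. A perpendicular of $S_i$ ending on the waist leads to at most two states, of value $(8L)^{i-1}$. One ending on a leg leads to two states, of value at most $(8L)^{i+1}$. By \eqref{bas} and the claim, each step multiplies the weighted sum of the values by at most
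$$
\frac{2L}{8L}+2L\beta\cdot8L=\frac12 .
$$
Hence $w_m\le8L\,2^{-m}$, and the Poincar\'e series converges at $s=1$.

The action is therefore discrete, it is faithful since $C$ is torsion free, and $\delta(C)\le1$. A nontrivial element which preserves a page or a line is loxodromic. For any other nontrivial element $\gamma$, the number $m$ associated with $\gamma^j$ grows linearly in $j$, so $\gamma$ is loxodromic by \eqref{qg}. Thus $\Pi$ is empty, and Theorem \ref{cohom} gives $\delta(C)=1$. $\Box$

\end{document}
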